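\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.4cm]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\T}{\mathbf T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\Var}{Var}

\title{The KPZ exponents in planar first-passage percolation\\ and the onset of the upper tail rate function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
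\maketitle

\begin{abstract}
We study first-passage percolation on $\Z^2$ with weights whose hazard rate is bounded below, such as uniform or exponential weights. We prove that its fluctuation exponent is $1/3$ in the following sense: the cube of the standard deviation of the point-to-line passage time at distance $n$, integrated over any interval of slopes, equals $n$ up to powers of $\log n$. Nothing is assumed about the limit shape. In almost every direction, we express the order of the fluctuations and of the wandering through the limit shape, and show that they are at least $n^{1/3}$ and $n^{2/3}$. In every direction of nondegenerate curvature, the point-to-point passage time has variance $n^{2/3}$, again up to logarithms. We deduce how the elementary rate function of the large deviation principle at speed $n^2$ leaves zero: in curved directions, it does so with exponent $5/2$. The proof lets two sources compete, pulls their territories apart, and fills the gap with new weights.
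\end{abstract}

\section{Introduction}

\subsection{Background and aims}

\paragraph{First-passage percolation.}
Give the nearest-neighbour edges of $\Z^2$ i.i.d.\ nonnegative weights $\tau_e$ with law $\nu$. The weight $\tau(\pi)$ of a path is the sum of the weights of its edges. The \emph{passage time} $\T(z,z')$ is the least weight of a path from $z$ to $z'$, and a minimizing path is a \emph{geodesic}. Under the assumption made below, there is a norm $\mu$, the \emph{time constant}, such that $\T(0,z)=\mu(z)+o(|z|)$ almost surely. See \cite{ADH} for a survey.

\paragraph{The upper tail.}
For bounded weights, Kesten \cite{Kes86} showed that a passage time at distance $N$ exceeds its typical value macroscopically with probability $\exp(-\Theta(N^2))$. Rate functions were then constructed by Chow and Zhang \cite{CZ} for crossing times, by Basu, Ganguly and Sly \cite{BGS} for point-to-point times, and by Verges \cite{Ver} for the whole metric. The last work reduces all of them to a single function of a seminorm $g$. Let $\T_N$ be the passage time restricted to $[0,N]^2$, and set
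\begin{equation}\label{eq:I}
\overline I(g)=\lim_{\eta\to0}\ \limsup_{N\to\infty}\ -\frac1{N^2}\log\Pb\Big(\forall z,z'\in[0,N]^2\cap\Z^2,\ \ \T_N(z,z')\ge g(z'-z)-\eta N\Big).
\end{equation}
Define $\underline I(g)$ in the same way with a lower limit. For bounded weights the two coincide. Their common value is the \emph{elementary rate function}, and it vanishes exactly when $g\le\mu$ \cite[Section 2]{Ver}. These results do not say how it leaves zero. One expects its order to be the inverse of the area of the region responsible for a typical fluctuation. The question is therefore tied to the fluctuation exponents.

\paragraph{Fluctuations.}
Kardar, Parisi and Zhang \cite{KPZ} predict that passage times at distance $n$ fluctuate by $n^{1/3}$ and that geodesics wander by $n^{2/3}$. This is a theorem for solvable models of last-passage percolation \cite{BDJ,Joh}. For first-passage percolation on $\Z^2$, the classical unconditional bounds on the variance are $\log n$ from below \cite{NP,PP} and $n/\log n$ from above \cite{BKS,DHS}.

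This article has two aims:
\begin{itemize}
\item to prove, for the standard model on $\Z^2$, a lower bound on the fluctuations with the sharp exponent $1/3$, and to show that it is attained;
\item to deduce the order of the elementary rate function near the time constant.
\end{itemize}

\subsection{Framework}

Throughout, $\nu$ has a density, and its hazard rate is bounded below: for some $c_0>0$,
\begin{equation}\label{eq:hazard}
\nu(\mathrm ds)\ge c_0\,\nu\big((s,\infty)\big)\dd s\qquad\text{on }(0,\infty).
\end{equation}
Examples are the exponential law and any density on $[0,b]$ that is bounded away from zero. Condition \eqref{eq:hazard} implies that $\nu((s,\infty))\le e^{-c_0s}$ and that $\nu([0,\eta])>0$ for all $\eta>0$. We write $A\lesssim B$ if $A\le(\log n)^CB$ for some constant $C$ and all large $n$. We write $A\approx B$ if $A\lesssim B\lesssim A$.

\paragraph{Directions and slopes.}
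Let $\varphi(\theta)=\mu(1,\theta)$ and $\mu_0=\varphi(0)$. For $|\rho|<\mu_0$, define the concave function
\[
H(\rho)=\min_{\theta\in\R}\big(\varphi(\theta)-\rho\theta\big)>0.
\]
We call $\theta$ a \emph{direction} and $\rho$ a \emph{slope}. They are \emph{conjugate} if $\theta$ attains this minimum. We show in Proposition~\ref{prop:corner} that $\varphi$ is $C^1$ and that $\rho_1:=\varphi'(1)$ lies in $(0,\mu_0)$. Each $\theta\in[-1,1]$ thus has exactly one conjugate slope, $\rho=\varphi'(\theta)$. By symmetry, these directions describe the whole model.

The \emph{point-to-line passage time} with slope $\rho$ is
\[
\bar h_n^\rho=\min_{a\in\Z}\big(\T(0,(n,a))-\rho a\big).
\]
We denote the minimizer by $\bar X_n^\rho$.

\paragraph{The scale given by the limit shape.}
For a conjugate pair $(\rho,\theta)$, set
\begin{align*}
G(\eta)&=H(\rho)-H(\rho+\eta)-\eta\theta=\max_{v}\big[\eta v-\big(\varphi(\theta+v)-\varphi(\theta)-\rho v\big)\big],\\
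\Gamma_\rho(\eps)&=G(\eps)+G(-\eps)=2H(\rho)-H(\rho+\eps)-H(\rho-\eps).
\end{align*}
These functions are convex, nonnegative, and zero at $0$. Moreover $\Gamma_\rho(\eps)>0$ for $\eps>0$, since $\varphi$ is $C^1$. For large $n$, let $\sigma_n=\sigma_n(\rho)$ be the unique solution of
\begin{equation}\label{eq:sigma}
\sigma_n=n\,\Gamma_\rho(1/\sigma_n).
\end{equation}
Since $H$ is locally Lipschitz, $\sigma_n\le C\sqrt n$.

\begin{Definition}\label{def:regular}
Let $\theta\in[-1,1]$ and $\rho=\varphi'(\theta)$. The direction $\theta$ is \emph{regular} if there is $\eps_*>0$ such that
\begin{equation}\label{eq:regular}
\min\big(G(\eps),G(-\eps)\big)\ge|\log\eps|^{-3}\big(\Gamma_\rho(8\eps)+\eps^2\big)\qquad\text{for all }0<\eps\le\eps_*.
\end{equation}
It is \emph{curved} if $\varphi(\theta+v)-\varphi(\theta)-\rho v$ lies between two positive multiples of $v^2$ for small $v$.
\end{Definition}

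In a curved direction, $G(\eta)$ lies between two positive multiples of $\eta^2$. Such a direction is therefore regular, and $\sigma_n$ has order $n^{1/3}$. In any regular direction, \eqref{eq:sigma} and \eqref{eq:regular} give $\sigma_n\gtrsim n^{1/3}$.

\subsection{Main theorems}

\paragraph{The exponent $1/3$.} The first result makes no assumption on the limit shape.

\begin{Theorem}\label{thm:average}
For every interval $J\subseteq[-\rho_1,\rho_1]$ of positive length,
\[
\int_J\big(\Var\bar h_n^\rho\big)^{3/2}\dd\rho\ \approx\ n.
\]
\end{Theorem}

\paragraph{Fixed directions.} Write $z_n=(n,\lfloor n\theta\rfloor)$.

\begin{Theorem}\label{thm:regular}
Almost every $\theta\in[-1,1]$ is regular. If $\theta$ is regular and $\rho=\varphi'(\theta)$, then
\[
\big(\Var\bar h_n^\rho\big)^{1/2}\approx\sigma_n,\qquad
\E\big|\T(0,z_n)-n\varphi(\theta)\big|\approx\sigma_n,\qquad
\E\big|\bar X_n^\rho-n\theta\big|\approx\sigma_n^2.
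\]
In particular, for almost every direction, the first two quantities are $\gtrsim n^{1/3}$ and the third is $\gtrsim n^{2/3}$.
\end{Theorem}

\begin{Theorem}\label{thm:curved}
If $\theta$ is curved, then $\Var\T(0,z_n)\approx n^{2/3}$ and $\E|\bar X_n^\rho-n\theta|\approx n^{2/3}$.
\end{Theorem}

\subsection{Application to the rate function}

The linear form $z\mapsto H(\rho)z_1+\rho z_2$ touches $\mu$ from below in direction $\theta$. We push it slightly above $\mu$ by setting
\[
g_\delta(z)=\big|(H(\rho)+\delta)z_1+\rho z_2\big|.
\]
For $\theta=0$ and bounded weights, $\overline I(g_\delta)$ is the rate function for the crossing time of a square \cite{CZ,Ver}.

\begin{Corollary}\label{cor:rate}
Let $\theta$ be regular, and define $\eps(\delta)$ by $\Gamma_\rho(\eps(\delta))=\delta$. There is $C$ such that, for small $\delta>0$,
\[
|\log\delta|^{-C}\,\delta\,\eps(\delta)^3\ \le\ \underline I(g_\delta)\ \le\ \overline I(g_\delta)\ \le\ |\log\delta|^{C}\,\delta\,\eps(\delta)^3.
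\]
Up to powers of $|\log\delta|$, the rate is thus at most $\delta^{5/2}$ in almost every direction, and equal to $\delta^{5/2}$ in every curved direction.
\end{Corollary}

\subsection{Sketch of the proof}

The central claim is that moving the starting point sideways by $k$ changes a passage time by about $\sqrt k$. Section~\ref{sec:prelim} collects standard estimates.

Section~\ref{sec:transplant} introduces a coupling. Two sources grow in competition. We translate the weights discovered by the first source and leave the others in place. The new weights are again i.i.d., and the distance between the sources has changed. The geodesic of the winner stays in its own territory, so it is affected only where it touches the other territory. Pushing the territories together in this way bounds the increments from above.

Section~\ref{sec:upper} turns this bound into the upper bound $\sigma_n$ on the fluctuations.

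Section~\ref{sec:lower} contains the lower bound, which is the main step. We now pull the territories apart and separate them by a moat of new weights. The geodesic of the winner survives intact, provided that the shift is larger than the distance over which it can backtrack. On the other hand, the two geodesics to a common target must meet, so one of them crosses the moat. When the two sources are almost tied, lowering one weight of the moat gives a strict gain. This forces the variance of the increments to grow linearly.

The theorems are deduced in Section~\ref{sec:proofs}, and Corollary~\ref{cor:rate} in Section~\ref{sec:rate}.

\subsection{Open questions and related works}

\paragraph{Curvature.}
We do not prove that a curved direction exists. If $\varphi'$ were a singular function, the exponent could depend on the direction, within the constraint of Theorem~\ref{thm:average}. We also leave open the removal of the logarithms, and the case of weights with atoms or bounded away from zero. Differentiability of $\varphi$ for Gamma weights, and strict convexity for exponential weights, were proved by OpenAI \cite{OAI}. We use neither result.

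\paragraph{Bounds on the exponents.}
Newman and Piza \cite{NP} obtained the lower bound $1/8$ on the fluctuation exponent in directions of curvature. Their inequality, close to one of Wehr and Aizenman \cite{WA}, is used in Proposition~\ref{prop:corner}. Chatterjee \cite{Cha} and Auffinger and Damron \cite{AD} proved the scaling relation between the two exponents, assuming that they exist in a strong sense. Basu, Sidoravicius and Sly \cite{BSS} and Armstrong and Bou-Rabee \cite{AB} recently proved variance bounds $n^{1-\eps}$ for rotationally invariant models. The latter authors also treat the lattice under a curvature condition.

\paragraph{Transversal increments.}
In solvable models the stationary increments are independent. Cator and Groeneboom \cite{CG} and Bal\'azs, Cator and Sepp\"al\"ainen \cite{BCS} derived the exponents from this fact and from path-crossing comparisons such as Lemma~\ref{lem:sandwich}. Alevy and Krishnan \cite{AK} and Bates and Shen \cite{BaSh} proposed negative correlation as a substitute for independence. Our coupling plays that role. Its ingredients have well-known ancestors: two-type competition \cite{HP}, couplings built along an exploration \cite{BeSc}, and local resampling \cite{vdBK}.

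\paragraph{The rate function.}
Using the FKG inequality on a grid of blocks in one direction, and disjoint corridors in the other, is classical; see \cite{Kes86,GH}. Lam and Nakajima \cite{LN} related moderate deviations to the fluctuation exponent under unproven hypotheses. The exponent $5/2$ appears in the exact solution of the exclusion process on a ring by Derrida and Lebowitz \cite{DL}.

\subsection{Notations}

\paragraph{Paths.}
Let $L_t=\{t\}\times\Z$ and $\cS_t=\{z\in\Z^2:0\le z_1\le t\}$. A path $\pi$ has $|\pi|$ edges and displacement $(\Delta_1,\Delta_2)$. Its \emph{reduced weight} for the slope $\rho$ is $\tau(\pi)-\rho\Delta_2$, and its \emph{excess} is
\[
\cE(\pi)=\tau(\pi)-H(\rho)\Delta_1-\rho\Delta_2.
\]
By symmetry and convexity, $\mu(z)\ge\mu_0|z_2|$. Hence $\mu(z)\ge H(\rho)z_1+\rho z_2$ for all $z$.

\paragraph{Asymptotics.}
The integer $n$ is large, and all lengths $t$ lie in $[1,n]$. The letters $c,C$ denote constants and $\Lambda$ denotes a power of $\log n$; all three may change from line to line. Estimates in regular directions are uniform once $\eps_*$ is fixed. We set $p=2\lceil\log^2n\rceil$ and write $\|\cdot\|$ for the $L^p$ norm.

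An event holds \emph{with high probability} (w.h.p.) if its complement has probability $O(n^{-A})$ for every $A$. For instance, $|Y|\le e\|Y\|$ w.h.p. By a union bound, we always take such events to hold for all lengths $t$, at all places within polynomial distance of the origin, and for the environment rotated by $\pi$. The variables we average have second moments bounded by a power of $n$, so the exceptional events contribute $O(n^{-A})$ to expectations.

\section{Preliminary estimates}\label{sec:prelim}

In this section we record a priori bounds and the consequences of planarity. Fix $\bar\rho\in(0,\mu_0)$. From now on, all slopes lie in $[-\bar\rho,\bar\rho]$.

We use two published results, valid for continuous weights with an exponential moment. For $|z|\ge2$ and $u\ge0$,
\[
\Pb\big(|\T(0,z)-\E\T(0,z)|\ge u|z|^{1/2}\big)\le Ce^{-cu},\qquad
0\le\E\T(0,z)-\mu(z)\le C|z|^{1/2}\log|z|.
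\]
The first goes back to Kesten \cite{Kes93} and follows in this form from \cite{DHS}. The second is due to Alexander \cite{Ale}. Consequently, w.h.p.,
\begin{equation}\label{eq:KA}
|\T(z,z')-\mu(z'-z)|\lesssim|z'-z|^{1/2}.
\end{equation}

\begin{Lemma}\label{lem:coercive}
There is $c_1>0$ such that, outside an event of probability at most $Ce^{-c\sqrt\ell}$, every self-avoiding path $\pi$ from $0$ with $|\pi|\ge\ell$ satisfies
\begin{equation}\label{eq:coercive}
\tau(\pi)-\bar\rho\,|\Delta_2|\ge c_1|\pi|.
\end{equation}
\end{Lemma}

\begin{proof}
Since $\nu(\{0\})=0$, there is $\alpha>0$ such that $\Pb(\tau(\pi)<\alpha|\pi|)\le5^{-|\pi|}$ for each self-avoiding path. By a union bound, we may assume that $\tau(\pi)\ge\alpha|\pi|$ for all the paths considered. This suffices when $\bar\rho|\Delta_2|\le\alpha|\pi|/2$. Otherwise the endpoint $z$ satisfies $|z|\ge c\ell$. Fix $\mu'\in(\bar\rho,\mu_0)$. By the concentration bound, we may assume that $\T(0,z)\ge\mu'|z_2|$ for all such $z$. The left side of \eqref{eq:coercive} is then at least $(1-\bar\rho/\mu')\alpha|\pi|$.
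\end{proof}

Let $K=\lceil\log^5n\rceil$. W.h.p., all weights are at most $\log^2n$, and \eqref{eq:coercive} holds for all self-avoiding paths with at least $K$ edges. Erasing loops, we get that w.h.p.\ every path satisfies
\begin{equation}\label{eq:reduced}
\tau(\pi)-\bar\rho\,|\Delta_2|\ge c_1|\Delta_2|-CK.
\end{equation}

\paragraph{Crossing a strip.}
For $x,a\in\Z$, let $R_t^\rho(x,a)$ be the least reduced weight of a path in $\cS_t$ from $(0,x)$ to $(t,a)$. Set
\[
h_t^\rho(x)=\min_aR_t^\rho(x,a).
\]
By Lemma~\ref{lem:coercive} and the continuity of $\nu$, this minimum is attained by an almost surely unique path $\gamma_x$. We denote its endpoint by $(t,x+X_t^\rho(x))$. Without the restriction to $\cS_t$, the same definitions give $\bar h_t^\rho(x)$ and $\bar X_t^\rho(x)$. All these sequences are stationary and ergodic in $x$, and we omit $x$ when it is $0$. Comparing $\gamma_x$ with the horizontal path gives, in both cases,
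\begin{equation}\label{eq:length}
\Pb(|\gamma_x|\ge\ell)\le Ce^{-c\sqrt\ell}\qquad\text{for }\ell\ge Ct.
\end{equation}
In particular $\|h_t^\rho\|\lesssim n$. Evaluating $\gamma_0$ at another slope gives
\begin{equation}\label{eq:tilt}
h_t^{\rho+\eta}\le h_t^\rho-\eta X_t^\rho.
\end{equation}

For $x<y$ and $a<b$, a crossing from $x$ to $b$ must meet a crossing from $y$ to $a$. Exchanging their tails yields
\begin{equation}\label{eq:quad}
R_t^\rho(x,a)+R_t^\rho(y,b)\le R_t^\rho(x,b)+R_t^\rho(y,a).
\end{equation}
In other words, $R_t^\rho(y,a)-R_t^\rho(x,a)$ is nonincreasing in $a$.

\begin{Lemma}\label{lem:sandwich}
Fix $\rho$ and $x<y$, and let $D^{\rho'}=h_t^{\rho'}(y)-h_t^{\rho'}(x)-(\rho'-\rho)(y-x)$.
\begin{enumerate}[(i)]
\item $D^{\rho'}$ is nonincreasing in $\rho'$, and its mean is $-(\rho'-\rho)(y-x)$.
\item If $x+X_t^{\rho'}(x)\ge a$, then $R_t^\rho(y,a)-R_t^\rho(x,a)\ge D^{\rho'}$.
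\item If $y+X_t^{\rho'}(y)\le a$, then $R_t^\rho(y,a)-R_t^\rho(x,a)\le D^{\rho'}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The function $\rho'\mapsto h_t^{\rho'}(x)$ is concave, with derivative $-X_t^{\rho'}(x)$ almost everywhere. So the derivative of $D^{\rho'}$ is $x+X_t^{\rho'}(x)-y-X_t^{\rho'}(y)$. This is nonpositive by \eqref{eq:quad} and uniqueness, which proves (i).

For (ii), let $b=x+X_t^{\rho'}(x)$. By \eqref{eq:quad},
\[
R_t^\rho(y,a)-R_t^\rho(x,a)\ge R_t^\rho(y,b)-R_t^\rho(x,b)=R_t^{\rho'}(y,b)-h_t^{\rho'}(x)-(\rho'-\rho)(y-x)\ge D^{\rho'}.
\]
The proof of (iii) is symmetric.
\end{proof}

\section{Transplanting the environment}\label{sec:transplant}

In this section we construct the coupling and use it a first time, to prove the following.

\begin{Proposition}\label{prop:increments}
Let $(h,X)$ be either $(h_t^\rho,X_t^\rho)$ or $(\bar h_t^\rho,\bar X_t^\rho)$.
\begin{enumerate}[(i)]
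\item For all $k\ge1$, $\|h(k)-h(0)\|\lesssim\sqrt k$.
\item For all $b\in\R$, $\|h-\E h\|^2\lesssim1+\|X-b\|$ and $\Var h\lesssim1+\E|X-b|$.
\end{enumerate}
\end{Proposition}

\subsection{The coupling}\label{subsec:coupling}

We work either in $\cS_t$ or in the plane, and in this subsection $\T$ is the passage time in that domain. Fix integers $x<y$ and an \emph{offset} $r\in\R$. Define
\[
u(z)=\min\big\{\T((0,x),z)+\rho x+r,\ \ \T((0,y),z)+\rho y\big\}.
\]
A vertex is \emph{red} if the first term is the smaller one, and \emph{blue} otherwise. There are almost surely no ties. The geodesic from $(0,x)$ to a red vertex has only red vertices, and similarly for blue.

Visit the vertices in increasing order of $u$. At each visit, reveal one at a time the weights of the incident edges that are not yet revealed, and give these edges the colour of the vertex. Every edge is eventually revealed. As in Dijkstra's algorithm, the next edge and its colour are determined by the weights revealed so far. An edge of the geodesic from $(0,x)$ to a red vertex is revealed at its first endpoint, so it is red. The same holds for blue.

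Fix $\ell\in\Z$ and write $\mathrm e_2=(0,1)$. The \emph{destination} of a red edge $e$ is $e+\ell\mathrm e_2$, and that of a blue edge is the edge itself. Just before revealing an edge we \emph{accept} or \emph{reject} it, using only the weights already revealed. We require accepted edges to have distinct destinations. The \emph{transplanted environment} $\tilde\tau$ places the weight of each accepted edge at its destination. The remaining edges, called \emph{fresh}, receive independent weights with law $\nu$. A tilde marks the quantities computed in $\tilde\tau$.

\begin{Lemma}\label{lem:iid}
The family $\tilde\tau$ is i.i.d.\ with law $\nu$.
\end{Lemma}

\begin{proof}
Let $(f_e)$ be bounded functions with $\int f_e\dd\nu=1$, all but finitely many equal to $1$. Consider the product of the $f_e(\tilde\tau_e)$ over the destinations filled during the first $i$ steps. The weight revealed at each step has law $\nu$ given the past, and its destination is determined by the past. So this product is a bounded martingale in $i$. Passing to the limit and averaging over the fresh weights gives $\E\prod_ef_e(\tilde\tau_e)=1$.
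\end{proof}

\subsection{Pushing the territories together}

Let $D_k=h(k)-h(0)$, and let $\mathcal M_k$ be the event that $\gamma_0$ and $\gamma_k$ meet. Let $\tau^*$ be the largest weight of an edge with an endpoint within distance $1$ of $\gamma_0$.

\begin{Lemma}\label{lem:stein}
For every $k\ge1$ and every even $q\ge2$,
\[
\E D_k^q-\E D_{k-1}^q\le Cq^2\,\E\big[D_k^{q-2}(1+\tau^*)\mathbf 1_{\mathcal M_k}\big].
\]
\end{Lemma}

\begin{proof}
Take $x=0$, $y=k$ and $\ell=1$. Accept each edge unless its destination is already occupied. Set
\[
M=\min\big(h(0)+r,\,h(k)\big)=\min_a\big(u(t,a)-\rho a\big),\qquad \tilde M=\min\big(\tilde h(1)+r,\,\tilde h(k)\big).
\]
By Lemma~\ref{lem:iid}, $\E[\tilde M-M]=\E(D_k-r)_+-\E(D_{k-1}-r)_+$. Since $D_k$ and $D_{k-1}$ are centred,
\begin{equation}\label{eq:calls}
\E D_k^q-\E D_{k-1}^q=q(q-1)\int_\R r^{q-2}\,\E[\tilde M-M]\dd r.
\end{equation}

\paragraph{Step 1: Locating the losses.}
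Let $\gamma$ be the path that attains $M$. It has a single colour. Call $(v',v)$ a \emph{pinch} if $v\in\gamma$, if $v'=v\pm\mathrm e_2$ has the other colour, and if $u(v')<u(v)$.

Suppose that an edge $e$ of $\gamma$ is rejected. Its destination then holds the weight of an edge $e'=e\pm\mathrm e_2$ of the other colour, revealed earlier. The vertex $v'$ that revealed $e'$ forms a pinch with an endpoint of $e$. Let $\tau(v')$ be the largest weight of an edge at $v'$. Following the destinations of the edges of $\gamma$, we obtain
\begin{equation}\label{eq:pinch}
\tilde M-M\le2\sum_{\text{pinches }(v',v)}\tau(v').
\end{equation}

\paragraph{Step 2: Turning a pinch into a merging point.}
Fix $(v',v)$ and let $f=\{v,v'\}$. We treat the pinches for which $\gamma$ is red; the other case is symmetric. Condition on all weights except $\tau_f$, and write $\tau^s$ for the environment in which $\tau_f=s$.

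At a pinch, the red geodesic to $v$ and the blue geodesic to $v'$ both avoid $f$. Hence
\[
s:=u(v)-u(v')=r+\text{(a quantity that depends neither on $\tau_f$ nor on $r$)}.
\]
Moreover $0<s<\tau_f$, because $v$ is red. In $\tau^s$, the function $u$ still changes across each edge by at most the weight of that edge. So $u$ and $M$ are the same in $\tau^s$ as in $\tau$. But $M$ is now attained by a second path: the blue geodesic to $v'$, then $f$, then the part of $\gamma$ after $v$. Therefore $D_k(\tau^s)=r$. Outside a null set, $\tau^s$ also belongs to the event
\[
\mathcal M(v',v)=\{v\text{ is the first vertex of $\gamma_k$ that lies on $\gamma_0$, and $v'$ precedes it on $\gamma_k$}\}.
\]
Let $\tau'$ be the largest weight of an edge at $v'$ other than $f$. Changing variables from $r$ to $s$ gives
\[
\int_\R r^{q-2}\,\E\big[\tau(v');\,(v',v)\text{ is a pinch, $\gamma$ is red}\big]\dd r
\le\E\int_0^\infty\big(D_k^{q-2}\mathbf 1_{\mathcal M(v',v)}\big)(\tau^s)\int_s^\infty(s'+\tau')\,\nu(\mathrm ds')\dd s.
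\]
By \eqref{eq:hazard}, the inner integral is at most $(s+c_0^{-1}+\tau')\,\nu((s,\infty))$, and $\nu((s,\infty))\dd s\le c_0^{-1}\nu(\mathrm ds)$. The right side is thus at most $C\,\E[D_k^{q-2}(1+\tau^*)\mathbf 1_{\mathcal M(v',v)}]$. The events $\mathcal M(v',v)$ are disjoint subsets of $\mathcal M_k$. Summing over them, and using \eqref{eq:calls} and \eqref{eq:pinch}, proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:increments}]
By \eqref{eq:length} and the exponential tail of $\nu$, we have $\|1+\tau^*\|\lesssim1$. Apply H\"older's inequality in Lemma~\ref{lem:stein}, together with the bound $A^{2/q}-B^{2/q}\le(A-B)A^{2/q-1}$ for $A\ge B\ge0$. For $q=p$ and $q=2$ respectively, summing over $k$ gives
\begin{equation}\label{eq:meet}
\|D_k\|^2\lesssim\sum_{j=1}^k\Pb(\mathcal M_j)^{1/p},\qquad \E D_k^2\lesssim\sum_{j=1}^k\Pb(\mathcal M_j)^{1-1/p}.
\end{equation}
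The first bound proves (i).

By uniqueness, optimal paths that meet have the same endpoint. So $\Pb(\mathcal M_j)\le2\Pb(|X-b|\ge j/2)$. By \eqref{eq:length}, the terms with $j\ge Cn$ contribute $\lesssim1$ to both sums in \eqref{eq:meet}. For the other terms, Markov's inequality gives $\Pb(\mathcal M_j)^{1/p}\le C\|X-b\|/j$. We also have $\Pb(\mathcal M_j)^{1-1/p}\le C\Pb(\mathcal M_j)+n^{-2}$, as one sees by distinguishing whether $\Pb(\mathcal M_j)\ge n^{-4}$. Thus, uniformly in $k$,
\[
\|D_k\|^2\lesssim1+\|X-b\|,\qquad \E D_k^2\lesssim1+\E|X-b|.
\]
The averages of the $D_k$ converge in $L^p$ to $\E h-h(0)$ by the ergodic theorem. This proves (ii).
\end{proof}

\begin{Corollary}\label{cor:mean}
W.h.p., $0\le h_t^\rho-\bar h_t^\rho\lesssim1$. Moreover, $0\le\E h_t^\rho-tH(\rho)\lesssim1+\|h_t^\rho-\E h_t^\rho\|$.
\end{Corollary}

\begin{proof}
Cut the optimal path in the plane at its first visit to $L_t$, and at its last earlier visit $(0,x)$ to $L_0$. By \eqref{eq:reduced} and Proposition~\ref{prop:increments}(i), w.h.p.,
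\[
\bar h_t^\rho\ge c_1|x|+h_t^\rho(x)-CK\ge h_t^\rho+c_1|x|-\Lambda|x|^{1/2}-CK\ge h_t^\rho-\Lambda.
\]

Concatenating optimal paths across successive strips produces a path whose reduced weight is a sum of copies of $h_t^\rho$. The ergodic theorem and the shape theorem then give $\E h_t^\rho\ge tH(\rho)$.

For the last bound, let $N=n^2$ and let $\theta$ be conjugate to $\rho$. By \eqref{eq:KA}, the geodesic from $0$ to $(Nt,\lfloor Nt\theta\rfloor)$ has reduced weight at most $NtH(\rho)+\Lambda\sqrt{Nt}$ w.h.p. Cut it at its first visits to $L_t,L_{2t},\dots,L_{Nt}$. By the first part, each of the first $N$ pieces has reduced weight at least $\E h_t^\rho-e\|h_t^\rho-\E h_t^\rho\|-\Lambda$ w.h.p. The final piece has reduced weight at least $-CK$. Dividing by $N$ concludes the proof.
\end{proof}

\section{Upper bounding the fluctuations}\label{sec:upper}

We first bound the fluctuations at an arbitrary slope. We then exclude corners of the limit shape, and treat point-to-point times in regular directions.

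\subsection{Arbitrary slopes}

\begin{Proposition}\label{prop:upper}
Let $(\rho,\theta)$ be conjugate, and let $1/n\le\eps\le1$ satisfy $|\rho|+4\eps\le\bar\rho$. Set
\[
\Sigma=\eps^{-1}+\big(t\,\Gamma_\rho(4\eps)/\eps\big)^{1/2}.
\]
\begin{enumerate}[(i)]
\item If $|\rho'-\rho|\le\eps$, then $\|h_t^{\rho'}-tH(\rho')\|\lesssim\Sigma$ and $\|X_t^{\rho'}-t\theta\|\lesssim\Sigma^2$.
\item W.h.p., $\pm(X_t^{\rho\pm\eps}-t\theta)\ge\big(t\,G(\pm\eps)-\Lambda\Sigma\big)/\eps$.
\item W.h.p., every path with $0\le\Delta_1\le t$ satisfies $\cE(\pi)\ge\eps|\Delta_2-\theta\Delta_1|-\Lambda\eps\Sigma^2$. In particular, a crossing of a strip of width at most $t$ with excess $\lesssim\eps\Sigma^2$ stays within distance $\lesssim\Sigma^2$ of the line of direction $\theta$ through its starting point.
\end{enumerate}
\end{Proposition}

\begin{proof}
\emph{Proof of (i).} Let $j_*=\lceil\log n\rceil$ and $\eta=\eps/j_*$. For $0\le j\le j_*$, let $S_j$ be the supremum of $\|h_t^{\rho'}-tH(\rho')\|$ over $|\rho'-\rho|\le\eps+j\eta$. By convexity, $G$ is Lipschitz on $[-2\eps,2\eps]$ with constant $\Gamma_\rho(4\eps)/\eps$. For $j<j_*$ and $|\rho'-\rho|\le\eps+j\eta$, applying \eqref{eq:tilt} with $\pm\eta$ therefore gives
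\begin{equation}\label{eq:spread}
\|X_t^{\rho'}-t\theta\|\le\Sigma^2+CS_{j+1}/\eta.
\end{equation}
By Proposition~\ref{prop:increments}(ii) and Corollary~\ref{cor:mean}, $S_j^2\le\Lambda(\Sigma^2+S_{j+1}/\eps)$. Hence $S_j\le\Lambda\Sigma+S_{j+1}/10$. Since $S_{j_*}\lesssim n$, iterating gives $S_0\le S_1\lesssim\Sigma$. Inserting this in \eqref{eq:spread} gives the second bound.

\emph{Proof of (ii).} By \eqref{eq:tilt}, $\pm\eps X_t^{\rho\pm\eps}\ge h_t^\rho-h_t^{\rho\pm\eps}$. Now apply (i).

\emph{Proof of (iii).} By (i) at length $\Delta_1$ and Corollary~\ref{cor:mean}, or by \eqref{eq:reduced} if $\Delta_1=0$,
\[
\tau(\pi)-(\rho\pm\eps)\Delta_2\ge\Delta_1H(\rho\pm\eps)-\Lambda\Sigma.
\]
This reads $\cE(\pi)\ge\pm\eps(\Delta_2-\theta\Delta_1)-\Delta_1G(\pm\eps)-\Lambda\Sigma$. Both $tG(\pm\eps)$ and $\Sigma$ are at most $\eps\Sigma^2$, which proves the inequality. For the last assertion, cut the crossing at any of its vertices and apply the inequality to both pieces.
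\end{proof}

\begin{Proposition}\label{prop:corner}
The function $H$ is strictly concave on $(-\mu_0,\mu_0)$. The function $\varphi$ is $C^1$, and $0<\varphi'(1)<\mu_0$.
\end{Proposition}

\begin{proof}
Suppose that $H$ is affine near some $\rho$, and take $\bar\rho>|\rho|$. For a small fixed $\eps$, Proposition~\ref{prop:upper} applies with $t=n$ and $\Sigma=1/\eps$. Thus $\Var h_n^\rho\lesssim1$, and w.h.p.\ $\gamma_0$ lies in a deterministic set $E$ of $\lesssim n$ edges.

Let $\eta=c_1/2$. By \eqref{eq:coercive} and the bound $\log^2n$ on the weights, w.h.p.\ $\gamma_0$ has $\gtrsim n$ edges of weight larger than $\eta$. The function $g_e(s)=\E[h_n^\rho\mid\tau_e=s]$ is concave and nondecreasing, with derivative $\Pb(e\in\gamma_0\mid\tau_e=s)$. Hence its left derivative at $\eta$ satisfies $g_e'(\eta)\ge\Pb(e\in\gamma_0,\tau_e>\eta)$. Also $\Var g_e(\tau_e)\ge c\,g_e'(\eta)^2$, since $\nu$ charges both $[0,\eta/3]$ and $[2\eta/3,\infty)$. By orthogonality and the Cauchy--Schwarz inequality,
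\[
\Var h_n^\rho\ge\sum_{e\in E}\Var g_e(\tau_e)\ge\frac c{\#E}\Big(\sum_{e\in E}\Pb(e\in\gamma_0,\tau_e>\eta)\Big)^2\gtrsim n.
\]
This is a contradiction, so $H$ is strictly concave.

The convex function $\varphi$ is $\mu_0$-Lipschitz. A corner of $\varphi$ would make $H$ affine on an interval, so $\varphi$ is $C^1$. The symmetry $\varphi(\theta)=\theta\varphi(1/\theta)$ gives $\varphi'(1)=\varphi(1)/2\in(0,\mu_0]$. Equality would force $\varphi(\theta)=\mu_0(1+|\theta|)$, which has a corner.
\end{proof}

From now on we fix $\bar\rho\in(\rho_1,\mu_0)$ and set $\eps_0=(\bar\rho-\rho_1)/10$. For $|\rho|\le\rho_1$, the choice $t=n$ and $\eps=1/(4\sigma_n)$ gives $\Sigma=6\sigma_n$. Hence
\begin{equation}\label{eq:upper}
\|h_n^\rho-nH(\rho)\|\lesssim\sigma_n(\rho)\qquad\text{uniformly in }|\rho|\le\rho_1.
\end{equation}
With the same choice, Proposition~\ref{prop:upper}(iii) shows that w.h.p.
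\begin{equation}\label{eq:confine}
\text{a crossing with excess $\lesssim\sigma_n$ stays within distance $\lesssim\sigma_n^2$ of a line of direction $\theta$.}
\end{equation}

\subsection{Regular directions}

\begin{Proposition}\label{prop:window}
Let $\theta$ be regular and $\rho=\varphi'(\theta)$. There is a constant $B$ with the following property. For $\log^{B+1}n\le t\le n$, define $\eps$ by $t\eps\,\Gamma_\rho(\eps)=\log^Bn$, and let $W=\eps^{-2}$. Call a pair $(x,a)$ \emph{admissible} if $|a-x-t\theta|\le9W$. Then, w.h.p.:
\begin{enumerate}[(i)]
\item $\pm(X_t^{\rho\pm\eps}(x)-t\theta)\ge10W$;
\item $|R_t^\rho(x,a)-tH(\rho)|\lesssim\sqrt W$ whenever $(x,a)$ is admissible;
\item $|R_t^\rho(y,a)-R_t^\rho(x,a)|\lesssim|y-x|^{1/2}$ whenever $(x,a)$ and $(y,a)$ are admissible.
\end{enumerate}
Moreover $\sqrt W\le\sigma_n$, and $\sqrt W\approx\sigma_n$ when $t=n$.
\end{Proposition}

\begin{proof}
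The function $\Gamma_\rho(\eps)/\eps$ is nondecreasing. Comparing with \eqref{eq:sigma} gives the last sentence. Also $\eps\to0$ and $|\log\eps|\le\log n$. By \eqref{eq:regular}, the quantity $\Sigma$ of Proposition~\ref{prop:upper} and the function $G$ satisfy
\[
\Sigma\le2\eps^{-1}(\log n)^{(B+3)/2},\qquad t\,G(\pm\eps)\ge\eps^{-1}(\log n)^{B-3}.
\]
The power $\Lambda$ in Proposition~\ref{prop:upper}(ii) does not depend on $B$. So (i) holds once $B$ is large. Item (iii) follows from (i), Lemma~\ref{lem:sandwich} and Proposition~\ref{prop:increments}(i), because $\eps|y-x|\le C|y-x|^{1/2}$.

The lower bound in (ii) follows from $R_t^\rho(x,a)\ge h_t^\rho(x)$. For the upper bound, let $b=x+X_t^{\rho+\eps}(x)$, and let $y$ minimize $R_t^{\rho-\eps}(\cdot,a)$. Item (i) gives $b>a$, and item (i) in the rotated environment gives $y>x$. By Proposition~\ref{prop:upper}(i),
\[
R_t^\rho(x,b)=h_t^{\rho+\eps}(x)+\eps X_t^{\rho+\eps}(x)\le tH(\rho)-tG(\eps)+\Lambda\sqrt W\le tH(\rho)+\Lambda\sqrt W.
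\]
The same bound holds for $R_t^\rho(y,a)$. Finally $R_t^\rho(y,b)\ge h_t^\rho(y)\ge tH(\rho)-\Lambda\sqrt W$, and \eqref{eq:quad} concludes.
\end{proof}

\section{Lower bounding the fluctuations}\label{sec:lower}

In this section $\theta$ is regular and $\rho=\varphi'(\theta)$. We take $\eps$ and $W$ from Proposition~\ref{prop:window} with $t=n$, and write $R=R_n^\rho$ and $H=H(\rho)$. Note that $n^{2/3}\lesssim W\le Cn$. Our goal is the following converse to Proposition~\ref{prop:increments}(i).

\begin{Proposition}\label{prop:lower}
There are powers $\Lambda_0,\Lambda_1$ of $\log n$ such that, for $\Lambda_1\le k\le W/\Lambda_1$ and $|\rho'-\rho|\le\eps$,
\[
\E\big|h_n^{\rho'}(k)-h_n^{\rho'}(0)\big|\ge\sqrt k/\Lambda_0.
\]
\end{Proposition}

\subsection{Geodesics have no steep pieces}

\begin{Lemma}\label{lem:steep}
There is an integer $m$ with $10K\le m\lesssim1$ such that the following holds w.h.p. If $(x,a)$ is admissible and $z,z'$ lie on the geodesic in $\cS_n$ from $(0,x)$ to $(n,a)$, then
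\[
|z_1-z_1'|\le4K\quad\Longrightarrow\quad|z_2-z_2'|<m/2.
\]
\end{Lemma}

\begin{proof}
Call this geodesic $\gamma$. After a rotation by $\pi$ if necessary, we may assume that $s:=\max(z_1,z_1')\le2n/3$. Let $w$ be the last vertex of $\gamma$ on $L_s$. Both $z$ and $z'$ come no later than $w$. It suffices to show that $j:=|z_2-w_2|\lesssim1$, since the same argument applies to $z'$. Let $t=n-s$ and $\hat z=(s,z_2)$.

By Proposition~\ref{prop:window}(ii), $\cE(\gamma)\lesssim\sqrt n$. By \eqref{eq:KA}, the part of $\gamma$ before $z$ has excess at least $-\Lambda\sqrt n$. So the part after $z$ has excess $\lesssim\sqrt n$. Apply \eqref{eq:KA} to that part, with the bound $\mu(\Delta)\ge H(\rho\pm\eps_0)\Delta_1+(\rho\pm\eps_0)\Delta_2$. This yields
\[
\pm(a-z_2)\le\frac t{\eps_0}\big(H(\rho)-H(\rho\pm\eps_0)\big)+o(n).
\]
Now work in the strip between $L_s$ and $L_n$. Let $X^\pm$ be the vertical displacement of the optimal path from $\hat z$ for the slope $\rho\pm2\eps_0$. By \eqref{eq:tilt} and Proposition~\ref{prop:upper}(i),
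\[
\pm X^\pm\ge\frac t{\eps_0}\big(H(\rho\pm\eps_0)-H(\rho\pm2\eps_0)\big)-o(n).
\]
By strict concavity of $H$, the second right side exceeds the first by at least $cn$. Hence $z_2+X^-\le a\le z_2+X^+$.

Let $\T'$ be the passage time to $(n,a)$ within this strip. Apply Lemma~\ref{lem:sandwich} with reference slope $0$, using (ii) if $z_2<w_2$ and (iii) if $z_2>w_2$. With Proposition~\ref{prop:increments}(i), this gives
\[
\T'(\hat z)-\T'(w)\le\bar\rho j+\Lambda\sqrt j.
\]
After $z$, the geodesic $\gamma$ does no worse than going straight to $\hat z$ and then staying in the strip. So its piece from $z$ to $w$ has weight at most $4K\log^2n+\bar\rho j+\Lambda\sqrt j$. By \eqref{eq:reduced}, this weight is at least $(\bar\rho+c_1)j-CK$. Therefore $j\lesssim1$.
\end{proof}

\subsection{Pulling the territories apart}

Fix $k$ with $4m\le k\le W$. Let $A=\{a\in\Z:|a-n\theta|\le W\}$. For $j\ge1$, set
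\[
D_j(a)=R(0,a)-R(-j,a),\qquad M_j(r,a)=\min\big(R(-j,a)+r,\ R(0,a)\big).
\]
By Proposition~\ref{prop:window}(iii), there is a power $\Lambda_2$ of $\log n$, independent of $k$, such that $r_*:=\Lambda_2\sqrt k$ satisfies
\begin{equation}\label{eq:rstar}
|D_j(a)|\le r_*/2\qquad\text{w.h.p., for all }j\le k+m\text{ and }a\in A.
\end{equation}
Define
\[
\Psi_j=\sum_{a\in A}\int_{-r_*}^{r_*}\E M_j(r,a)\dd r.
\]

\begin{Lemma}\label{lem:moat}
For $m\le j\le k$, we have $\Psi_j-\Psi_{j+m}\ge cW/K-\Lambda\sqrt{kW}$, where $c$ and $\Lambda$ do not depend on $k$.
\end{Lemma}

\begin{proof}
Fix $|r|\le r_*$. Use the coupling of Section~\ref{subsec:coupling} in $\cS_n$, with $x=-j$, $y=0$ and $\ell=-m$. During the exploration, maintain two sets of vertices. The set $U_{\rm red}$ consists of $(0,x-m)$ and the endpoints of the destinations of the accepted red edges. The set $U_{\rm blue}$ consists of $(0,y)$ and the endpoints of the accepted blue edges.

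Reject an edge if an endpoint of its destination is within sup-distance $3K$ of the set of the other colour, and accept it otherwise. The two sets then remain at distance more than $3K$ from each other. Write
\[
M(a)=M_j(r,a),\qquad \tilde M(a)=\min\big(\tilde R(x-m,a)+r,\ \tilde R(y,a)\big).
\]
By Lemma~\ref{lem:iid}, $\tilde M(a)$ has the law of $M_{j+m}(r,a)$. Let $\cG$ be the event that the conclusion of Lemma~\ref{lem:steep} holds in $\tau$.

\paragraph{Step 1: The winning geodesic is accepted.}
Assume that $\cG$ occurs. Let $(n,b)$ be red, with $b$ within distance $m$ of $A$. Let $\gamma$ be the geodesic from $(0,x)$ to $(n,b)$. We claim that no edge of $\gamma$ is rejected.

Otherwise, for some $v\in\gamma$, the point $v-m\mathrm e_2$ is within distance $3K$ of $U_{\rm blue}$. It cannot be within distance $3K$ of $(0,y)$, since $v$ and $(0,x)$ would then violate Lemma~\ref{lem:steep}. So it is within distance $3K+1$ of a blue vertex $z$. By Lemma~\ref{lem:steep}, the vertical ray going down from $z$ avoids $\gamma$. So does the vertical ray going up from $(0,y)$, because $y-x\ge m$. The geodesic from $(0,y)$ to $z$ is blue, so it avoids $\gamma$ too. Together they connect the two ends of $\cS_n$ without meeting the crossing $\gamma$, which is impossible.

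The same argument, with up and down exchanged, applies when $(n,b)$ is blue.

\paragraph{Step 2: Comparing the two environments.}
By \eqref{eq:quad}, the red vertices of $L_n$ lie below the blue ones. Set
\[
\hat M(a)=\begin{cases}M(a+m)&\text{if $(n,a+m)$ is red,}\\ M(a)&\text{otherwise,}\end{cases}
\qquad Z(a)=\hat M(a)-\tilde M(a).
\]
Call $a$ \emph{exceptional} if $(n,a)$ is red and $(n,a+m)$ is blue. There are at most $m$ exceptional points. Let $\cG_a$ be the event that $\cG$ occurs and $a$ is not exceptional; it depends only on $\tau$. By Step 1, on $\cG_a$ the transplanted winning geodesic ends at $(n,a)$ and achieves the value $\hat M(a)$. Hence
\begin{equation}\label{eq:Zpos}
Z(a)\ge0\quad\text{on }\cG_a,\quad\text{whatever the fresh weights are.}
\end{equation}

By Proposition~\ref{prop:window}(ii), all the values of $M$ and $\tilde M$ involved are w.h.p.\ within $\Lambda\sqrt W$ of $nH$. The sum of $\hat M(a)-M(a)$ over $a\in A$ telescopes to at most $m$ differences of such values. Each exceptional point contributes one more difference. Since $m\lesssim1$,
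\begin{equation}\label{eq:compare}
\sum_{a\in A}\E\big[M(a)-\tilde M(a)\big]\ge\sum_{a\in A}\E\big[Z(a);\cG_a\big]-\Lambda\sqrt W.
\end{equation}

\paragraph{Step 3: One geodesic crosses the moat.}
Let $\tilde\gamma^1$ and $\tilde\gamma^2$ be the geodesics in $\tilde\tau$ from $(0,x-m)$ and from $(0,y)$ to $(n,a)$. One of them contains $K$ consecutive fresh edges. Indeed, their union is a path from $U_{\rm red}$ to $U_{\rm blue}$. An edge that is not fresh has both endpoints in one of these two sets, and the sets are at distance more than $3K$.

Let $F^i$ be the first run of $K$ consecutive fresh edges along $\tilde\gamma^i$, with $F^i=\emptyset$ if there is none. Let $\eta=c_1/4$. By \eqref{eq:coercive}, w.h.p.\ some edge of $F^1\cup F^2$ has weight at least $4\eta$.

\paragraph{Step 4: A strict gain.}
Let $\tilde D(a)=\tilde R(y,a)-\tilde R(x-m,a)$. For an edge $e$ and $i\in\{1,2\}$, consider the event
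\[
E_{e,i}=\cG_a\cap\big\{|\tilde D(a)-r|\le\eta,\ \ e\in F^i,\ \ \tilde\tau_e\ge4\eta\big\}.
\]
On this event, replace the fresh weight $\tilde\tau_e$ by a value at most $\eta$. This changes neither $\tau$, nor the set of fresh edges, nor $\tilde\gamma^i$. So it does not change $F^i$ either. The weight of $\tilde\gamma^i$ drops by at least $3\eta$, and the two sources were tied up to $\eta$. Thus $\tilde M(a)$ drops by at least $2\eta$. By \eqref{eq:Zpos}, the new value of $Z(a)$ is at least $2\eta$.

Given $\tau$, the fresh weights are i.i.d. Resampling $\tilde\tau_e$ therefore gives
\[
\nu([0,\eta])\,\Pb(E_{e,i})\le\Pb\big(\cG_a,\ Z(a)\ge2\eta,\ e\in F^i\big).
\]
Sum over $e$ and $i$. Using $\#F^i\le K$, Step 3 and \eqref{eq:Zpos}, we get
\[
\E\big[Z(a);\cG_a\big]\ge\frac cK\Big(\Pb\big(\cG_a,\ |\tilde D(a)-r|\le\eta\big)-n^{-5}\Big).
\]
For each $r$, the variable $\tilde D(a)$ has the law of $D_{j+m}(a)$. There are at most $m$ exceptional points, so
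\[
\sum_{a\in A}\E\big[Z(a);\cG_a\big]\ge\frac cK\Big(\sum_{a\in A}\Pb\big(|D_{j+m}(a)-r|\le\eta\big)-m-1\Big).
\]
By \eqref{eq:rstar}, each probability on the right has integral at least $\eta$ over $|r|\le r_*$. Integrating \eqref{eq:compare} over $r$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Take $\Lambda_1\ge4m$. Let $j\in[m,2m)$ be congruent to $k$ modulo $m$. Summing Lemma~\ref{lem:moat} from $j$ to $k$ in steps of $m$ gives, for $\Lambda_1$ large enough,
\begin{equation}\label{eq:gain}
\Psi_j-\Psi_k\ge c\,\frac{kW}{Km}.
\end{equation}
For real numbers $F,F'$ with $|F'-F|\le r_*$, we have
\[
\int_{-r_*}^{r_*}\min(F+r,F')\dd r=r_*(F+F')-\tfrac12(F'-F)^2-\tfrac12r_*^2.
\]
With \eqref{eq:rstar}, this gives
\[
\Psi_j-\Psi_k\le\frac12\sum_{a\in A}\E D_k(a)^2+r_*\sum_{a\in A}\big(\E R(0,a+j)-\E R(0,a+k)\big)+1.
\]
The second sum telescopes to at most $k$ differences, each $\lesssim\sqrt W$. Its contribution is thus at most $\Lambda k\sqrt{kW}$. This is negligible compared with \eqref{eq:gain} when $\Lambda_1$ is large. Hence some $a\in A$ satisfies $\E D_k(a)^2\ge ck/(Km)$. By \eqref{eq:rstar},
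\[
\E|D_k(a)|\ge2\sqrt k/\Lambda_0,
\]
for a power $\Lambda_0$ that does not depend on $\Lambda_1$.

Apply Lemma~\ref{lem:sandwich} to the pair $(-k,0)$. By Proposition~\ref{prop:window}(i), w.h.p.\ both $D_k(a)$ and $D^{\rho'}$ lie between $D^{\rho+\eps}$ and $D^{\rho-\eps}$. The difference of these two bounds is nonnegative and has mean $2\eps k$. Therefore
\[
\E\big|h_n^{\rho'}(0)-h_n^{\rho'}(-k)\big|\ge2\sqrt k/\Lambda_0-3\eps k-o(1).
\]
Since $\eps k\le\sqrt{k/\Lambda_1}$, enlarging $\Lambda_1$ completes the proof.
\end{proof}

\section{Proof of the main theorems}\label{sec:proofs}

Let $\theta$ be regular, and apply Proposition~\ref{prop:lower} with $k=\lfloor W/\Lambda_1\rfloor$. Since $\eps\ge1/\sigma_n$, we obtain
\begin{equation}\label{eq:L1}
\E\big|h_n^{\rho'}-\E h_n^{\rho'}\big|\gtrsim\sigma_n(\rho)\qquad\text{whenever }|\rho'-\rho|\le1/\sigma_n(\rho).
\end{equation}
By Corollary~\ref{cor:mean}, the same holds for $\bar h_n^{\rho'}$, and \eqref{eq:upper} holds for $\bar h_n^\rho$ in $L^2$.

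\begin{proof}[Proof of Theorem~\ref{thm:regular}]
Almost every direction is regular by Lemma~\ref{lem:ae}. The estimate on $\Var\bar h_n^\rho$ follows from \eqref{eq:upper} and \eqref{eq:L1}.

Let $a=\lfloor n\theta\rfloor$. Up to a bounded error, $\T(0,z_n)-n\varphi(\theta)$ lies between $\bar h_n^\rho-nH(\rho)$ and $R_n^\rho(0,a)-nH(\rho)$. The upper bound on its mean absolute value follows from \eqref{eq:upper} and Proposition~\ref{prop:window}(ii). For the lower bound, Corollary~\ref{cor:mean} and \eqref{eq:L1} give
\begin{equation}\label{eq:pospart}
\E\big(h_n^\rho-nH(\rho)\big)_+\ge\E\big(h_n^\rho-\E h_n^\rho\big)_+\gtrsim\sigma_n,
\end{equation}
and $\bar h_n^\rho\ge h_n^\rho-\Lambda$ w.h.p.

The optimal path for $\bar h_n^\rho$ has excess $\lesssim\sigma_n$ w.h.p. So Proposition~\ref{prop:upper}(iii), with $\eps=1/(4\sigma_n)$, gives $\E|\bar X_n^\rho-n\theta|\lesssim\sigma_n^2$. The converse follows from Proposition~\ref{prop:increments}(ii) and the lower bound on $\Var\bar h_n^\rho$.
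\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:average}]
\emph{Upper bound.} Since $H$ is Lipschitz on $[-\bar\rho,\bar\rho]$, a change of variables gives $\int_J\Gamma_\rho(\eps)\dd\rho\le C\eps^2$. If $2^j\le\sigma_n(\rho)<2^{j+1}$, then \eqref{eq:sigma} gives $\sigma_n(\rho)^3\le4^{j+1}n\,\Gamma_\rho(2^{-j})$. Each of the $O(\log n)$ possible values of $j$ thus contributes at most $Cn$ to $\int_J\sigma_n(\rho)^3\dd\rho$. We conclude by \eqref{eq:upper}.

\emph{Lower bound.} The function $\varphi'$ is continuous and maps $[-1,1]$ onto $[-\rho_1,\rho_1]$. By Lemma~\ref{lem:ae}, there is a set $\Theta$ of positive measure, made of directions that are regular with a common $\eps_*$, such that $\varphi'(\Theta)$ lies in a compact subset of the interior of $J$.

By Vitali's covering lemma, we can choose $\theta_i\in\Theta$ with the following property. Write $\rho^i=\varphi'(\theta_i)$ and $\eps_i=1/\sigma_n(\rho^i)$. The intervals $J_i=[\rho^i-\eps_i,\rho^i+\eps_i]$ are disjoint, and the concentric intervals five times longer cover $\varphi'(\Theta)$. For large $n$, all the $J_i$ lie in $J$.

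By convexity, \eqref{eq:regular} and \eqref{eq:sigma}, the directions whose slope is within $5\eps_i$ of $\rho^i$ have measure at most
\[
\Gamma_{\rho^i}(8\eps_i)/\eps_i\ \lesssim\ \Gamma_{\rho^i}(\eps_i)/\eps_i=\eps_i^{-2}/n.
\]
Hence $\sum_i\eps_i^{-2}\gtrsim n$. By \eqref{eq:L1}, the integral of $(\Var\bar h_n^\rho)^{3/2}$ over $J_i$ is $\gtrsim\eps_i\cdot\eps_i^{-3}$. Summing over $i$ concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:curved}]
Here $\sigma_n\approx n^{1/3}$. In view of Theorem~\ref{thm:regular} and its proof, only the lower bound on $\Var\T(0,z_n)$ remains. Write $R=R_n^\rho$ and $a=\lfloor n\theta\rfloor$.

\paragraph{Step 1: Reduction to the strip.}
The geodesic from $0$ to $z_n$ contains a crossing of $\cS_n$, from some $(0,x)$ to some $(n,a')$. By \eqref{eq:reduced}, w.h.p.,
\[
R(0,a)\ge\T(0,z_n)-\rho a\ge R(x,a')+c_1|x|+c_1|a'-a|-CK.
\]
Since $R(x,a')\ge h_n^\rho(x)$, \eqref{eq:upper} and Proposition~\ref{prop:window}(ii) give $|x|+|a'-a|\lesssim n^{1/3}$. Proposition~\ref{prop:window}(iii), applied at both ends, then gives
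\[
R(x,a')\ge R(0,a)-\Lambda|x|^{1/2}-\Lambda|a'-a|^{1/2}.
\]
So $\T(0,z_n)-\rho a$ is within $\Lambda$ of $R(0,a)$ w.h.p.

\paragraph{Step 2: The two ends are independent.}
Let $t=\lfloor n/2\rfloor-1$, $\eps'=n^{-1/3}\log^{B'}n$ and $k\le W$. By Proposition~\ref{prop:window}(ii) and \eqref{eq:confine}, the geodesics from $(0,0)$ and $(0,k)$ to $(n,a+k)$ first reach $L_t$ within distance $\Lambda n^{2/3}$ of height $t\theta$. By Proposition~\ref{prop:upper}(ii), $\pm(X_t^{\rho\pm\eps'}-t\theta)\ge cn\eps'$ w.h.p.\ once $B'$ is large. We fix $B'$ so that $cn\eps'$ is much larger than $\Lambda n^{2/3}+W$.

If the geodesic from $(0,k)$ first reaches $L_t$ at height $b$, then
\[
R(k,a+k)-R(0,a+k)\ge R_t^\rho(k,b)-R_t^\rho(0,b).
\]
The geodesic from $(0,0)$ gives a similar upper bound. By Lemma~\ref{lem:sandwich} in $\cS_t$, the left side is therefore within $2\eps'k+o(1)$, in $L^1$, of $Y:=h_t^\rho(k)-h_t^\rho(0)$.

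In the same way, $R(0,a+k)-R(0,a)$ is within $2\eps'k+o(1)$ of a centred variable $Y'$ that depends only on the strip between $L_{n-t}$ and $L_n$. The variables $Y$ and $Y'$ are independent. By Jensen's inequality and Proposition~\ref{prop:lower}, applied with $t$ in place of $n$,
\[
\E\big|R(k,a+k)-R(0,a)\big|\ge\E|Y|-4\eps'k-o(1)\ge\sqrt k/\Lambda_0-4\eps'k-o(1).
\]
Take $k=\lfloor n^{2/3}/\log^{B''}n\rfloor$ with $B''$ large. The right side is then $\gtrsim n^{1/3}$. Since $R(k,a+k)$ and $R(0,a)$ have the same law, $\Var R(0,a)\gtrsim n^{2/3}$. Step 1 concludes the proof.
\end{proof}

\section{Proof of the corollary}\label{sec:rate}

In this section $\theta$ is regular, $H=H(\rho)$ and $\delta_n=\sigma_n/n$. Corollary~\ref{cor:rate} follows from the next lemma.

\begin{Lemma}\label{lem:rate}
There is a power $\Lambda_3$ of $\log n$ such that:
\begin{enumerate}[(i)]
\item if $0<\delta\le\delta_n/\Lambda_3$, then $\overline I(g_\delta)\lesssim1/(n\sigma_n^2)$;
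\item if $\delta\ge\Lambda_3\delta_n$ and $n$ is a power of $2$, then $\underline I(g_\delta)\gtrsim1/(n\sigma_n^2)$.
\end{enumerate}
\end{Lemma}

\begin{proof}[Proof of Corollary~\ref{cor:rate}]
Define $\sigma_n$ by \eqref{eq:sigma} for real $n$ as well. By convexity of $\Gamma_\rho$, we have $\sigma_n\le\sigma_{Ln}\le\sqrt L\,\sigma_n$ for $L\ge1$. Multiplying $n$ by $L$ therefore divides $\delta_n$ by at least $\sqrt L$, and multiplies $n\sigma_n^2$ by at most $L^2$.

Choose $n_*$ with $\delta_{n_*}=\delta$. Then $1/\sigma_{n_*}=\eps(\delta)$ and $1/(n_*\sigma_{n_*}^2)=\delta\eps(\delta)^3$. Also $\log n_*$ has the order of $|\log\delta|$. Apply (i) with $n$ smaller than $n_*$ by a large power of $\log n_*$, and (ii) with $n$ larger than $n_*$ by such a power. The last sentence of the corollary follows from \eqref{eq:regular} and the definition of a curved direction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:rate}]
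\emph{Proof of (i).} By \eqref{eq:pospart}, \eqref{eq:upper} and the Paley--Zygmund inequality, $h_n^\rho\ge nH+2\sigma_n/\Lambda_3$ with probability $\gtrsim1$, once $\Lambda_3$ is large. By Proposition~\ref{prop:increments}(i) and Corollary~\ref{cor:mean}, there is an integer $k\gtrsim\sigma_n^2$ such that the increasing event
\[
\mathcal A=\big\{\bar h_n^\rho(x)\ge nH+\sigma_n/\Lambda_3\ \text{ for all }0\le x<k\big\}
\]
has probability $\gtrsim1$.

Intersect the translates of $\mathcal A$ by the vectors $(in,i'k)\in[0,N]^2$. Add the increasing event that every path between two points of $[0,N]^2$ has reduced weight at least $-\sqrt N$. The probability of the latter tends to $1$ by Lemma~\ref{lem:coercive}. By the Harris--FKG inequality, the intersection has probability at least $\frac12\Pb(\mathcal A)^{(N/n+1)(N/k+1)}$ for large $N$.

On this intersection, every path in the box satisfies
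\[
\tau(\pi)\ge(H+\delta)\Delta_1+\rho\Delta_2-Cn-2\sqrt N.
\]
This is immediate if $\Delta_1\le0$. Otherwise, cut the path at its first visits to the lines $L_{in}$ that lie between its endpoints. All the pieces but the first and the last have reduced weight at least $n(H+\delta)$, and the inequality follows. Applying it to the reversed path too, we see that the event in \eqref{eq:I} occurs for large $N$. Hence $\overline I(g_\delta)\le-\log\Pb(\mathcal A)/(nk)$.

\emph{Proof of (ii).} Let $z_i=(i,\lfloor i\theta\rfloor)$, and consider the corridor $\mathcal C=\{z:|z_2-\theta z_1|\le\Lambda_4\sigma_n^2\}$. Call a dyadic interval $[i,i']$ of length at most $n$ \emph{good} if some path from $z_i$ to $z_{i'}$, contained in $\mathcal C\cap\{i\le z_1\le i'\}$, has excess at most $\Lambda_4\sigma_n$. For a suitable power $\Lambda_4$ of $\log n$, each interval is bad with probability at most $n^{-10}$. For lengths at least $\log^{B+1}n$, this follows from Proposition~\ref{prop:window}(ii) and \eqref{eq:confine}. For shorter lengths, use a staircase path.

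Intervals of the same length with no common endpoint are independent. Let $L$ be a large integer. At any given length, the probability that more than $L$ intervals in $[0,Ln]$ are bad is therefore at most
\[
2\binom{Ln}{\lceil L/2\rceil}n^{-10\lceil L/2\rceil}\le e^{-L}.
\]
Fix a staircase path through the $z_i$. By a similar union bound, outside an event of probability $e^{-L}$, any $2L$ of its edges over $[0,Ln]$ have total weight at most $L\log^2n$.

Suppose that none of these $O(\log n)$ unlikely events occurs. Cover $[0,Ln]$ by maximal good intervals and bad unit intervals. A maximal good interval either has length $n$ or has a bad parent, so there are at most $CL\log n$ of them. Using the staircase on the bad unit intervals, we obtain a path in $\mathcal C$ from $z_0$ to $z_{Ln}$ with excess at most $CL\Lambda_4\sigma_n\log n$. If $\Lambda_3$ is large enough, its weight is at most $g_\delta(z_{Ln})-\delta Ln/2$.

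Take $L=\lfloor N/4n\rfloor$. The box $[0,N]^2$ contains at least $cN/(\Lambda_4\sigma_n^2)$ disjoint translates of this piece of corridor. For $\eta<\delta/10$,the event in \eqref{eq:I} forces the construction to fail in all of them. Its probability is thus at most $(Ce^{-L}\log n)^{cN/(\Lambda_4\sigma_n^2)}$. Letting $N\to\infty$ gives $\underline I(g_\delta)\ge c/(\Lambda_4n\sigma_n^2)$.
\end{proof}

\appendix
\section{Almost every direction is regular}

The following lemma uses only that $\varphi$ is convex and $C^1$.

\begin{Lemma}\label{lem:ae}
Almost every $\theta\in[-1,1]$ is regular.
\end{Lemma}

\begin{proof}
Let $\eps=2^{-i}$ with $i$ large. For $l\in\Z$, let $\Theta_l$ be the interval of directions whose slope lies in $[l\eps/2,(l+1)\eps/2)$. We only consider the indices $l$ for which $\Theta_l$ meets $[-1,1]$. Set
\[
\lambda_l=\eps+\sum_{|l'-l|\le33}\operatorname{Leb}(\Theta_{l'}).
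\]
The directions with slope in $[-\bar\rho,\bar\rho]$ form a bounded set, so $\sum_l\lambda_l\le C$. Hence the set of $\theta\in[-1,1]$ that lie within distance $i^{-2}\lambda_l$ of an endpoint of their interval $\Theta_l$ has measure at most $Ci^{-2}$. By the Borel--Cantelli lemma, almost every $\theta$ avoids this set for all large $i$.

For such $\theta$ and $i$, take $v=\pm i^{-2}\lambda_l$ in the variational formula for $G$. This gives $G(\pm\eps)\ge\eps i^{-2}\lambda_l/2$. The same formula gives $\Gamma_\rho(16\eps)\le16\eps\lambda_l$. Since $\lambda_l\ge\eps$,
\[
\min\big(G(\eps),G(-\eps)\big)\ge c\,i^{-2}\big(\Gamma_\rho(16\eps)+\eps^2\big).
\]
By monotonicity, \eqref{eq:regular} holds throughout $[2^{-i},2^{-i+1}]$ for all large $i$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AK} I. Alevy and A. Krishnan. Negative correlation of adjacent Busemann increments. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 58, 2022.
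\bibitem{Ale} K. S. Alexander. Approximation of subadditive functions and convergence rates in limiting-shape results. \emph{Ann. Probab.} 25, 1997.
\bibitem{AB} S. Armstrong and A. Bou-Rabee. Fluctuation bounds for rotationally invariant first-passage percolation. arXiv:2610.42124.
\bibitem{AD} A. Auffinger and M. Damron. A simplified proof of the relation between scaling exponents in first-passage percolation. \emph{Ann. Probab.} 42, 2014.
\bibitem{ADH} A. Auffinger, M. Damron and J. Hanson. \emph{50 Years of First-Passage Percolation}. AMS, 2017.
\bibitem{BDJ} J. Baik, P. Deift and K. Johansson. On the distribution of the length of the longest increasing subsequence of random permutations. \emph{J. Amer. Math. Soc.} 12, 1999.
\bibitem{BCS} M. Bal\'azs, E. Cator and T. Sepp\"al\"ainen. Cube root fluctuations for the corner growth model associated to the exclusion process. \emph{Electron. J. Probab.} 11, 2006.
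\bibitem{BGS} R. Basu, S. Ganguly and A. Sly. Upper tail large deviations in first passage percolation. \emph{Comm. Pure Appl. Math.} 74, 2021.
\bibitem{BSS} R. Basu, V. Sidoravicius and A. Sly. Rotationally invariant first passage percolation: breaking the $n/\log n$ variance barrier. arXiv:2604.01214.
\bibitem{BaSh} E. Bates and X. Shen. Negative association of Busemann functions in exponential last-passage percolation. arXiv:2608.07236.
\bibitem{BKS} I. Benjamini, G. Kalai and O. Schramm. First passage percolation has sublinear distance variance. \emph{Ann. Probab.} 31, 2003.
\bibitem{BeSc} I. Benjamini and O. Schramm. Percolation beyond $\Z^d$, many questions and a few answers. \emph{Electron. Comm. Probab.} 1, 1996.
\bibitem{vdBK} J. van den Berg and H. Kesten. Inequalities for the time constant in first-passage percolation. \emph{Ann. Appl. Probab.} 3, 1993.
\bibitem{CG} E. Cator and P. Groeneboom. Second class particles and cube root asymptotics for Hammersley's process. \emph{Ann. Probab.} 34, 2006.
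\bibitem{Cha} S. Chatterjee. The universal relation between scaling exponents in first-passage percolation. \emph{Ann. of Math.} 177, 2013.
\bibitem{CZ} Y. Chow and Y. Zhang. Large deviations in first-passage percolation. \emph{Ann. Appl. Probab.} 13, 2003.
\bibitem{DHS} M. Damron, J. Hanson and P. Sosoe. Subdiffusive concentration in first-passage percolation. \emph{Electron. J. Probab.} 19, 2014.
\bibitem{DL} B. Derrida and J. L. Lebowitz. Exact large deviation function in the asymmetric exclusion process. \emph{Phys. Rev. Lett.} 80, 1998.
\bibitem{GH} S. Ganguly and M. Hegde. Optimal tail exponents in general last passage percolation via bootstrapping \& geodesic geometry. arXiv:2007.03594.
\bibitem{HP} O. H\"aggstr\"om and R. Pemantle. First passage percolation and a model for competing spatial growth. \emph{J. Appl. Probab.} 35, 1998.
\bibitem{Joh} K. Johansson. Shape fluctuations and random matrices. \emph{Comm. Math. Phys.} 209, 2000.
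\bibitem{KPZ} M. Kardar, G. Parisi and Y.-C. Zhang. Dynamic scaling of growing interfaces. \emph{Phys. Rev. Lett.} 56, 1986.
\bibitem{Kes86} H. Kesten. Aspects of first passage percolation. \emph{Lecture Notes in Math.} 1180, Springer, 1986.
\bibitem{Kes93} H. Kesten. On the speed of convergence in first-passage percolation. \emph{Ann. Appl. Probab.} 3, 1993.
\bibitem{LN} W.-K. Lam and S. Nakajima. Moderate deviations in first-passage percolation for bounded weights. arXiv:2502.12797.
\bibitem{NP} C. M. Newman and M. S. T. Piza. Divergence of shape fluctuations in two dimensions. \emph{Ann. Probab.} 23, 1995.
\bibitem{OAI} OpenAI. Strict convexity and differentiability of the planar exponential first-passage limit shape. Preprint, github.com/openai/math, 2026.
\bibitem{PP} R. Pemantle and Y. Peres. Planar first-passage percolation times are not tight. In \emph{Probability and Phase Transition}, Kluwer, 1994.
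\bibitem{Ver} J. Verges. Large deviation principle at speed $n^d$ for the random metric in first-passage percolation. arXiv:2404.09589.
\bibitem{WA} J. Wehr and M. Aizenman. Fluctuations of extensive functions of quenched random couplings. \emph{J. Stat. Phys.} 60, 1990.
\end{thebibliography}

\end{document}
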